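\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\eo}{e_{\mathrm{orb}}}

\title{Strong convergence of random permutation representations\\ of cocompact Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Covers of a closed hyperbolic orbifold are encoded by factorizations of the identity in which some factors have prescribed order. We prove that uniformly random permutation representations of any cocompact Fuchsian group converge strongly to the regular representation. This extends the theorem of Magee, Puder and van Handel (2025) on orientable surface groups to groups with torsion, to non-orientable quotients and to covers with prescribed ramification. We also find the limit of the expected number of fixed points of every element of infinite order. The proof combines Littlewood's factorization of characters with the Gauss--Bonnet formula. As a consequence, random covers have no new eigenvalue below $1/4-o(1)$, and the spectral gap of the surface defined by a random $7$-regular triangulation tends to $1/4$.
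\end{abstract}

\section{Introduction}

Let $\Gamma$ be a discrete group of isometries of the hyperbolic plane $\HH$. The covers of degree $n$ of $\Gamma\backslash\HH$ are encoded by homomorphisms $\phi:\Gamma\to S_n$. Such a homomorphism gives a representation $\pi_\phi$ of $\Gamma$ on the vectors of $\mathbb{C}^n$ with sum zero. Random homomorphisms are said to \emph{converge strongly} if, for every $y$ in the group algebra of $\Gamma$,
\begin{equation}\label{eq:intro}
\|\pi_\phi(y)\|\longrightarrow\|\reg(y)\|\qquad\text{in probability as }n\to\infty,
\end{equation}
where $\reg$ is the regular representation on $\ell^2(\Gamma)$. This property leads to optimal spectral gaps for random covers \cite{HM23}.

For uniformly random $\phi$, strong convergence was proved by Bordenave and Collins for free groups \cite{BC19}, by Magee, Puder and van Handel for closed orientable surface groups \cite{MPvH25}, and by Barbieri and Jezernik for free products of finite groups \cite{BJ26}. A key step for surface groups is the analysis of fixed points by Magee and Puder \cite{MP23} (see also \cite{Cas26}). Puder and Zimhoni \cite{PZ22} extended this analysis to free products of finite, free and orientable surface groups. They showed that for $\gamma$ of infinite order
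\begin{equation}\label{eq:introfix}
\E[\fix\phi(\gamma)]\longrightarrow\#\{H\le\Gamma:\ \gamma\in H,\ H\text{ is infinite cyclic or infinite dihedral}\},
\end{equation}
and asked which other groups behave in this way. To our knowledge, both \eqref{eq:intro} and \eqref{eq:introfix} have remained open for every cocompact Fuchsian group with torsion, and for non-orientable surface groups. For these groups, the number of homomorphisms and their typical transitivity were known \cite{LS04,MSP07}.

We prove \eqref{eq:intro} and \eqref{eq:introfix} for \emph{every discrete cocompact group of isometries of $\HH$ without reflections} (Theorems \ref{thm:strong} and \ref{thm:fix}). Strong convergence also holds when the ramification is prescribed, within the typical range or below it, and in particular for uniformly random covers that are smooth surfaces. For instance, take a uniformly random rooted orientable triangulation of genus $g$ whose vertices all have degree $7$. Make each face an equilateral hyperbolic triangle with angles $2\pi/7$. The first nonzero Laplace eigenvalue of the resulting surface $X_g$ satisfies (Corollary \ref{coro:hypermaps})
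\[
\lambda_1(X_g)\longrightarrow\tfrac14\qquad\text{in probability as }g\to\infty.
\]

We start from the method used by Fang \cite{Fan14} to relate hypermaps to constellations. It expresses a count of factorizations by the Frobenius formula, and then factorizes the characters at classes such as $[m^k]$ by a theorem of Littlewood \cite{Lit51}. In the quantitative form due to Fomin and Lulov \cite{FL95}, this factorization says that such a character is roughly at most the $m$-th root of the dimension. The exponent $1/m$ is the weight of a cone point of order $m$ in the orbifold Euler characteristic, a fact used in \cite{LS04,MSP07} to count all covers. We use it locally. We count the covers that contain a given convex piece by a sum with one partition for each region cut out by the boundary of the piece. The Gauss--Bonnet formula then shows that all terms but two are negligible.

The character estimates are in Section \ref{sec:char} and the count of convex pieces is in Section \ref{sec:fix}. In Section \ref{sec:strong} we deduce strong convergence by the polynomial method of \cite{CGTvH24,MPvH25}, which was adapted to fractional powers of $n$ in \cite{BJ26}.

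\section{Preliminaries}

\subsection{Covers and passports}

We fix a discrete cocompact group $\Gamma$ of isometries of $\HH$ without reflections. The quotient $O=\Gamma\backslash\HH$ is a closed surface with $r\ge0$ cone points of orders $m_1,\dots,m_r\ge2$. The group has a presentation with relations $x_j^{m_j}=1$ and $R=1$, where
\[
R=[a_1,b_1]\cdots[a_g,b_g]\,x_1\cdots x_r\qquad\text{or}\qquad R=a_1^2\cdots a_g^2\,x_1\cdots x_r,
\]
according to whether $O$ is orientable or not. We write $e$ for the topological Euler characteristic. The orbifold Euler characteristic $\eo$ is obtained from it by subtracting $1-1/m$ for each cone point of order $m$. We put $\kappa=-\eo(O)>0$ and $M=\operatorname{lcm}(1,m_1,\dots,m_r)$.

A homomorphism $\phi:\Gamma\to S_n$ defines the cover $X_\phi=\Gamma\backslash(\HH\times\{1,\dots,n\})$ of $O$. We denote by $\Gamma_i$ the stabilizer of the point $i$.

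A \emph{passport} of degree $n$ is a tuple $\cC=(\cC_1,\dots,\cC_r)$ of conjugacy classes of $S_n$ such that the elements of $\cC_j$ have order dividing $m_j$ and $\prod_j\sgn\cC_j=1$. If $\cC_j$ has $c_{j,d}$ cycles of length $d$, we put
\[
\alpha_{j,d}=d\,c_{j,d}\,n^{-d/m_j}.
\]
Let $\alpha$ be the vector of the $\alpha_{j,d}$ with $d\mid m_j$ and $d<m_j$. The passport is \emph{tame} if all entries of $\alpha$ lie in $[0,2]$. In that case $\alpha_{j,m_j}=1+o(1)$. Covers without cone points correspond to $\alpha=0$. We write $\Hom_\cC$ for the set of $\phi$ with $\phi(x_j)\in\cC_j$ for all $j$, and $\E_\cC$ for the uniform average over this set.

All asymptotic statements are for $n\to\infty$ and are uniform over tame passports. The letter $C$ denotes constants that may change from line to line.

We write $(n)_k=n(n-1)\cdots(n-k+1)$. Suppose that a class $\mathcal{K}$ of $S_n$ has $c_d$ cycles of length $d$, and that $\mathcal{K}'$ is obtained by deleting $k_d$ of them for each $d$. Then
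\begin{equation}\label{eq:ratio}
\frac{|\mathcal{K}'|}{|\mathcal{K}|}=\frac{\prod_d d^{k_d}(c_d)_{k_d}}{(n)_k},\qquad k=\sum_d dk_d,
\end{equation}
where $\mathcal{K}'$ is empty if some $k_d>c_d$. This is also the probability that a uniform element of $\mathcal{K}$ contains given disjoint cycles of these lengths.

\subsection{Characters of the symmetric group}

We refer to \cite{JK81} for standard facts. For $\lambda\vdash n$, let $\rho_\lambda$ be the irreducible representation of $S_n$ in Young's real orthogonal form, $\chi^\lambda$ its character and $f^\lambda$ its dimension. If $\theta\subset\lambda$ has $k$ fewer boxes, the branching rule gives
\begin{equation}\label{eq:branch}
f^\theta\le f^\lambda\le n^kf^\theta .
\end{equation}
The \emph{level} of $\lambda$ is $\lev\lambda=n-\max(\lambda_1,\lambda^t_1)$, where $\lambda^t$ is the transpose. We write $\mu[n]$ for the partition $(n-|\mu|,\mu_1,\mu_2,\dots)$. For $\ell=|\mu|\le n/2$, counting the standard tableaux whose first row starts with $1,\dots,\ell$ gives the lower bound in
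\begin{equation}\label{eq:dim}
\binom{n-\ell}{\ell}f^\mu\le f^{\mu[n]}\le n^\ell .
\end{equation}
We need the following version of an estimate from \cite{LS04}.

\begin{lem}\label{lem:zeta}
Fix $s>0$ and let $n$ be large. A partition $\lambda\vdash n$ of level $\ell$ has $f^\lambda\ge n^{\ell/4}$ if $\ell\le n^{2/3}$, and $f^\lambda\ge2^{n^{2/3}/3}$ otherwise. For $1\le L\le\sqrt n$, we have
\[
\sum_{\lev\lambda\ge L}(f^\lambda)^{-s}\le n^{-sL/5}.
\]
\end{lem}

\begin{proof}
We may assume $\lambda_1\ge\lambda_1^t$. The first bound follows from \eqref{eq:dim}. Let $\ell>n^{2/3}$ and $k=\lfloor n^{2/3}/2\rfloor$. If $\lambda_1\ge n^{2/3}$, then $\lambda$ contains some $\theta[3k]$ with $|\theta|=k$, so $f^\lambda\ge\binom{2k}{k}\ge2^k$. Otherwise all hook lengths are at most $2n^{2/3}$, so $f^\lambda\ge2^n$. There are at most $2^\ell$ partitions of level $\ell\ge1$, and at most $\exp(3\sqrt n)$ partitions in all. The sum is therefore at most $\sum_{\ell\ge L}(2n^{-s/4})^\ell+\exp(3\sqrt n)\,2^{-sn^{2/3}/3}$.
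\end{proof}

Let $F$ be a compact connected surface, orientable or not. Consider its covers of degree $k$ that are branched over given interior points with local monodromies in classes $\mathcal{K}_j$. Label the fiber over one point of each boundary circle, and require the boundary monodromies to be given permutations $h_i$. By the Frobenius formula, the number of these covers, each weighted by the inverse of its number of automorphisms, is
\begin{equation}\label{eq:frob}
(k!)^{-e(F)}\sum_{\lambda\vdash k}(f^\lambda)^{e(F)}\prod_j\frac{|\mathcal{K}_j|\,\chi^\lambda(\mathcal{K}_j)}{f^\lambda}\prod_i\chi^\lambda(h_i).
\end{equation}
For closed $F$, see \cite[Section 3]{LS04}. The general case follows by capping each boundary circle with a disc containing a branch point. In particular,
\begin{equation}\label{eq:Z}
\frac{|\Hom_\cC|}{n!}=(n!)^{-e(O)}Z\prod_j|\cC_j|,\qquad Z=Z(\cC)=\sum_{\lambda\vdash n}(f^\lambda)^{e(O)}\prod_j\frac{\chi^\lambda(\cC_j)}{f^\lambda}.
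\end{equation}

\section{Characters evaluated at elements of order dividing $m$}\label{sec:char}

This section derives the following bound from Littlewood's factorization. We then use it to reduce uniform homomorphisms to tame passports.

\begin{thm}\label{thm:char}
Fix $m\ge2$ and $\varepsilon>0$, and let $n$ be large. Let $\sigma\in S_n$ satisfy $\sigma^m=1$ and have at most $3n^{d/m}$ cycles of length $d$ for each $d$. Then for every $\lambda\vdash n$,
\[
|\chi^\lambda(\sigma)|\le(f^\lambda)^{1/m+\varepsilon}.
\]
If $\lambda$ has level $\ell\le n/4$, then $|\chi^\lambda(\sigma)|\le C^\ell(f^\lambda)^{1/m}$, where $C$ depends only on $m$.
\end{thm}

\subsection{From factorization to bounds}

Let $\omega(\theta)=f^\theta/|\theta|!$ be the inverse of the product of the hook lengths of $\theta$. For $\theta\vdash mk$, Littlewood's theorem (\cite{Lit51}, see \cite[Theorem 3.1]{Fan14}) states that $\chi^\theta([m^k])$ vanishes unless $\theta$ has empty $m$-core. In that case
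\[
\chi^\theta([m^k])=\pm\,k!\,\omega(\theta^{(1)})\cdots\omega(\theta^{(m)}),
\]
where $(\theta^{(1)},\dots,\theta^{(m)})$ is the $m$-quotient. By comparing the hooks of the quotient with those of $\theta$, Fomin and Lulov \cite{FL95} deduced that
\begin{equation}\label{eq:FL}
|\chi^\theta([m^k])|\le k!\,m^k\,\omega(\theta)^{1/m}.
\end{equation}
We also use the expansion of the Jacobi--Trudi determinant along its first row, which reads
\begin{equation}\label{eq:JT}
\chi^{\mu[n]}(\sigma)=\sum_\theta(-1)^{|\mu|-|\theta|}\sum_{I}\chi^\theta(\sigma|_I).
\end{equation}
Here $\mu/\theta$ is a vertical strip, and $I$ runs over the $\sigma$-invariant sets of size $|\theta|$.

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $\theta\vdash k$, and let $\tau\in S_k$ satisfy $\tau^m=1$ and have $k_d$ cycles of length $d$. We remove the cycles of length $d<m$ by the Murnaghan--Nakayama rule. Border strips of length $d$ correspond to corners of the $d$-quotient, so there are at most $d\sqrt{2k}$ choices at each step. Removing $d$ boxes multiplies $\omega$ by at most $k^d$. Since $d/m\le1/2$, inequality \eqref{eq:FL} gives
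\begin{equation}\label{eq:short}
|\chi^\theta(\tau)|\le k_m!\,m^{k_m}\,\omega(\theta)^{1/m}\prod_{d<m}(2dk)^{k_d}\le C^k\,\omega(\theta)^{1/m}\prod_{d\mid m}k_d!.
\end{equation}
The last step uses $k^{k_d}\le\exp(k)\,k_d!$.

Let $\lambda$ have level $\ell\le n/4$. Up to transposition, $\lambda=\mu[n]$ with $|\mu|=\ell$. In \eqref{eq:JT} there are at most $2^\ell$ choices of $\theta$, and at most $2^\ell$ cycle types $(k_d)$ for $\sigma|_I$. Each type occurs for at most $3^\ell n^{|\theta|/m}/\prod_dk_d!$ sets $I$. By \eqref{eq:short},
\[
|\chi^\lambda(\sigma)|\le C^\ell\max_{\theta\subset\mu}\big(n^{|\theta|}\omega(\theta)\big)^{1/m}\le C^\ell\big(n^\ell\omega(\mu)\big)^{1/m}.
\]
By \eqref{eq:dim}, $n^\ell\omega(\mu)\le2^\ell f^\lambda$. This proves the second assertion. With Lemma \ref{lem:zeta}, it also proves the first one for $\ell\le n^{2/3}$.

For $\ell>n^{2/3}$, we apply the first inequality of \eqref{eq:short} to $\lambda$ and $\sigma$. We have $(k_m!\,m^{k_m})^m\le(n+m)!$, and $\sigma$ has $O(\sqrt n)$ cycles shorter than $m$. Hence $|\chi^\lambda(\sigma)|\le n^{C\sqrt n}(f^\lambda)^{1/m}$, and Lemma \ref{lem:zeta} gives $n^{C\sqrt n}\le(f^\lambda)^\varepsilon$.
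\end{proof}

\subsection{Reduction to tame passports}

\begin{coro}\label{coro:Z}
For tame passports, $Z=2+o(1)$. In particular, $\Hom_\cC$ is nonempty for large $n$.
\end{coro}

\begin{proof}
The two partitions of level $0$ contribute $1$ each. By Theorem \ref{thm:char}, every other term of \eqref{eq:Z} is at most $(f^\lambda)^{-\kappa/2}$ in absolute value, and Lemma \ref{lem:zeta} applies.
\end{proof}

Let $h_n$ be the number of solutions of $\sigma^m=1$ in $S_n$. We quote two results. First, $h_n/h_{n-1}\sim n^{1-1/m}$ \cite[Theorem 6]{Mul97}. Second, for fixed $\varepsilon>0$ and large $n$, the average of $|\chi^\lambda(\sigma)|$ over these solutions is at most $(f^\lambda)^{1/m+\varepsilon}$ for all $\lambda$ \cite[Theorem B(ii)]{MSP07}.

\begin{prop}\label{prop:tame}
The passport of a uniform element of $\Hom(\Gamma,S_n)$ is tame with probability $1-O(n^{-2})$, and every $\alpha_{j,d}$ tends to $1$ in probability.
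\end{prop}

\begin{proof}
First let the $\cC_j$ be the classes of independent uniform solutions of $\sigma^{m_j}=1$. We omit the index $j$. Uniformly for $k\le\log^2n$,
\[
\E[(c_d)_k]=d^{-k}(n)_{dk}\,h_{n-dk}/h_n=\big((1+o(1))\,n^{d/m}/d\big)^k.
\]
The cases $k=1,2$ show that $\alpha_d\to1$ in probability. The case $k=\lfloor\log^2n\rfloor$ shows that the event $\mathcal{B}$ that some entry of $\alpha$ exceeds $2$ has probability smaller than any power of $n$.

For odd $m$ the sign of the class is $1$. For even $m$, replacing $m$ fixed points by an $m$-cycle changes the sign. It multiplies the size of the class by $(c_1)_m/(m(c_m+1))$, which tends to $1$ in probability. So each sign has probability $1/2+o(1)$. It follows that $\cC$ is a tame passport with probability at least $1/2-o(1)$. Since $Z\ge0$, we get $\E[Z]\ge1-o(1)$.

By \eqref{eq:Z}, the passport of a uniform homomorphism has density $Z/\E[Z]$ with respect to this law. The density is bounded outside $\mathcal{B}$, so it remains to show that $\E[Z1_{\mathcal{B}}]=O(n^{-2})$. Fix a large $L$. The terms of $Z$ of level less than $L$ are polynomially bounded, so they are negligible on $\mathcal{B}$. By independence and the second quoted result, the other terms contribute at most $\sum_{\lev\lambda\ge L}(f^\lambda)^{-\kappa/2}\le n^{-2}$.
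\end{proof}

\section{Fixed points of random actions}\label{sec:fix}

Let $\gamma\in\Gamma$ have infinite order, with axis $A$ and translation length $l(\gamma)$. Since $\Gamma$ has no reflections, the stabilizer of $A$ acts faithfully on $A$, and is infinite cyclic or infinite dihedral. Let $\mathcal{H}_\gamma$ be the set of its subgroups containing $\gamma$. This is the set that appears in \eqref{eq:introfix}. The quotient of the stabilizer by $\langle\gamma\rangle$ is cyclic or dihedral of order $O(l(\gamma))$, so $|\mathcal{H}_\gamma|=O(l(\gamma)^2)$.

For a finitely generated $H\le\Gamma$, each cone point of $H\backslash\HH$ lies above some cone point $j$ of $O$, with a local degree $d<m_j$. Let $w_H(\alpha)$ be the product of the corresponding $\alpha_{j,d}$. Thus $w_H=1$ if $H$ is torsion-free.

\begin{thm}\label{thm:fix}
For $\gamma$ of infinite order and tame passports $\cC$,
\[
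\E_\cC[\fix\phi(\gamma)]=\sum_{H\in\mathcal{H}_\gamma}w_H(\alpha)+o(1).
\]
For uniform $\phi\in\Hom(\Gamma,S_n)$, we have $\E[\fix\phi(\gamma)]\to|\mathcal{H}_\gamma|$.
\end{thm}

As in \cite{MP23,PZ22}, we will reduce the theorem to counting embedded subsurfaces. We first give an exact formula for this count, and then estimate it.

\subsection{A state sum for convex pieces}

Fix an infinite finitely generated subgroup $H\le\Gamma$, and let $K_H$ be the convex hull of its limit set. It is a line if $H$ is virtually cyclic. Otherwise it is $\HH$ or a region bounded by disjoint geodesics. The quotient $H\backslash K_H$ is compact. We define
\[
\emb_H(\phi)=\#\{i:\ H\le\Gamma_i,\text{ and }gK_H\cap K_H=\emptyset\text{ for all }g\in\Gamma_i\setminus H\}.
\]
By compactness and discreteness, the set of $g\in\Gamma$ with $gK_H\cap K_H\ne\emptyset$ does not change when $K_H$ is replaced by a sufficiently small neighborhood.

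Let $Y$ be the closed $\eta$-neighborhood of $H\backslash K_H$ in $H\backslash\HH$, for a small $\eta>0$. Its boundary, which may be empty, has geodesic curvature $\tanh\eta>0$. We perturb $\partial Y$ slightly, keeping the curvature positive, so that its image $D$ in $O$ avoids the cone points and has only transverse double points. Then $\emb_H(\phi)$ is the number of lifts of $Y\to O$ to an embedding of $Y$ in $X_\phi$. We have $\eo(Y)=0$ if $H$ is virtually cyclic, and $\eo(Y)<0$ otherwise.

The double points of $D$ are called \emph{crossings}. They cut $D$ into \emph{edges}, which are arcs or circles. The components of $O\setminus D$, completed to surfaces with corners, are called \emph{regions}. There are twice as many arcs as crossings, and
\begin{equation}\label{eq:euler}
e(O)=\sum_Fe(F)-\#\{\text{arcs}\}+\#\{\text{crossings}\}.
\end{equation}
For a region $F$, let $n_F$ be $n$ minus the number of sheets of $Y$ over $F$. Each edge $a$ has an \emph{inner} side, over which $Y$ has one more sheet, and an \emph{outer} side. The values of $n_F$ on these sides are denoted by $n_a$ and $n_a+1$. Around a crossing $v$, the values are $n_v,n_v+1,n_v+2,n_v+1$ in cyclic order.

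Let $F_j$ be the region containing the $j$-th cone point. Let $\cC_j^Y$ be the class obtained from $\cC_j$ by deleting the cycles of the local monodromy of $Y$ at that point.

A \emph{state} assigns a partition $\lambda_F\vdash n_F$ to each region, so that along every edge the inner partition is contained in the outer one. Around a crossing $v$ we then read partitions $\nu,\mu,\lambda,\mu'$ with $\nu\subset\mu,\mu'\subset\lambda$. Let $t$ be the content of the box $\lambda/\mu$ minus that of $\mu/\nu$. We put $s_v=1/t$ if $\mu=\mu'$, and $s_v=\sqrt{1-1/t^2}$ otherwise. Finally, we define
\begin{align}
Z_Y&=\sum_{\text{states}}\ \prod_F(f^{\lambda_F})^{e(F)}\prod_j\frac{\chi^{\lambda_{F_j}}(\cC_j^Y)}{f^{\lambda_{F_j}}}\prod_v\frac{s_v}{\sqrt{f^\mu f^{\mu'}}},\label{eq:state}\\
\Lambda_Y&=\prod_F\Big(\frac{n!}{n_F!}\Big)^{e(F)}\prod_{\text{arcs }a}\frac{n_a!}{n!}\ \prod_v\frac{n!}{n_v!}.\notag
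\end{align}
The sum $Z_Y$ is an analogue, for the chain $S_{n-1}\subset S_n$, of Witten's formula for Wilson loops \cite{Wit91}. See \cite{Dah26} for a recent use of such formulas for unitary groups. Young's orthogonal form also plays a central role in \cite{MP23}.

\begin{prop}\label{prop:state}
Let $\cC$ be tame and $n$ large. If some $\cC_j^Y$ is empty, then $\emb_H=0$. Otherwise,
\[
\E_\cC[\emb_H]=\frac{Z_Y}{Z}\,\Lambda_Y\prod_j\frac{|\cC_j^Y|}{|\cC_j|}.
\]
\end{prop}

\begin{proof}
The first statement is clear. The quantity $W=\frac1{n!}\sum_{\phi\in\Hom_\cC}\emb_H(\phi)$ counts covers together with an embedding of $Y$ over $O$, weighted by inverse numbers of automorphisms.

Removing $Y$ leaves a cover of degree $n_F$ of each region $F$, with branching classes $\cC_j^Y$. Along each edge, the inner cover is identified with the outer cover minus one sheet. At each crossing, the two middle fibers are distinct subsets of the largest fiber, and the two resulting inclusions of the smallest fiber in the largest agree. Conversely, from such data we recover the cover and the embedding by gluing the unmatched sheets to $\partial Y$.

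At a crossing with $n_v=k$, we label the smallest fiber by $1,\dots,k$, in one of $k!$ ways. In each middle fiber, the extra sheet gets the label $k+1$. Each of these two labelings extends to the largest fiber, and the two extensions differ by the transposition $(k+1\ k+2)$. On an edge that is a circle, we label the inner fiber over one point, in one of $n_a!$ ways.

Transport along an edge $a$ is now a permutation $g_a\in S_{n_a}$ on the inner side. On the outer side it is the same permutation, seen in $S_{n_a+1}$. Each boundary monodromy of a region is the product of the $g_a^{\pm1}$ along that boundary, with the above transposition inserted at every corner that is the largest quadrant of its crossing. Given the $g_a$, the covers of the regions are chosen independently and are counted by \eqref{eq:frob}. Therefore
\begin{equation}\label{eq:W}
W=\frac{\prod_{\text{arcs }a}n_a!}{\prod_vn_v!}\ \E\Big[\prod_F\big(\text{formula \eqref{eq:frob} for }F\big)\Big],
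\end{equation}
where the $g_a$ are independent and uniform.

We expand the characters of the boundary monodromies in matrix entries. The matrices are orthogonal, so reversing an edge only transposes its matrix. Each $g_a$ occurs once for its inner partition $\mu$ and once for its outer partition $\lambda$. By Schur orthogonality and the branching rule, the average vanishes unless $\mu\subset\lambda$, and then
\[
\E[\rho_\lambda(g_a)_{ij}\,\rho_\mu(g_a)_{kl}]=(\iota_{\mu\lambda})_{ik}(\iota_{\mu\lambda})_{jl}/f^\mu .
\]
Here $\iota_{\mu\lambda}$ is the isometric inclusion that adds a box to standard tableaux. A circle thus contributes $1$. At a crossing, the indices contract to
\[
\tr\big(\iota_{\nu\mu'}^t\,\iota_{\mu'\lambda}^t\,\rho_\lambda((k+1\ k+2))\,\iota_{\mu\lambda}\,\iota_{\nu\mu}\big)=f^\nu s_v,
\]
by Young's orthogonal form. We split the factor $1/f^\mu$ of each arc equally between its ends. The four ends at $v$ have inner partitions $\nu,\nu,\mu,\mu'$, so $v$ contributes $s_v/\sqrt{f^\mu f^{\mu'}}$ in total.

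The expectation in \eqref{eq:W} is therefore $Z_Y\prod_F(n_F!)^{-e(F)}\prod_j|\cC_j^Y|$. We conclude by dividing by \eqref{eq:Z} and using \eqref{eq:euler}.
\end{proof}

\subsection{Estimating the state sum}

\begin{prop}\label{prop:emb}
For tame passports, $\E_\cC[\emb_H]=n^{\eo(Y)}\big(w_H(\alpha)+o(1)\big)$.
\end{prop}

\begin{proof}
Let $P$ run over all points of $Y$ above the cone points of $O$. Let $d_P$ be the local degree at $P$, and $m_P$ the order of the cone point below. The numbers $n-n_F$, $n-n_a$ and $n-n_v$ count the points of $Y$ above a generic point of $F$, above a point of $a$, and above $v$. The Riemann--Hurwitz formula and \eqref{eq:ratio} thus give
\[
\Lambda_Y\sim n^{e(Y)+\sum_P(d_P-1)},\qquad
\prod_j\frac{|\cC_j^Y|}{|\cC_j|}=n^{\sum_P(d_P/m_P-d_P)}\big(w_H(\alpha)+o(1)\big).
\]
The two exponents add up to $\eo(Y)$. We may now assume that all $\cC_j^Y$ are nonempty, and by Corollary \ref{coro:Z} it suffices to prove $Z_Y=2+o(1)$. We fix a region $F_0$ and distinguish three kinds of states.

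\emph{States whose partitions all have level $0$.} The state made of rows has weight $1$. The state made of columns has weight $(-1)^V\prod_j\sgn\cC_j^Y$, where $V$ is the number of crossings. To compute this sign, we label the sheets of $Y$ itself as in the previous proof, with inner and outer sides exchanged. In each region, the product of the signs of the boundary and local monodromies is $1$. Over all regions, each edge permutation occurs twice, and each crossing gives one transposition. Hence
\[
(-1)^V=\prod_j\sgn\cC_j\,\sgn\cC_j^Y=\prod_j\sgn\cC_j^Y,
\]
and the second state also has weight $1$.

\emph{States with $\lev\lambda_{F_0}\ge L$.} Every $\lambda_F$ is obtained from $\lambda_{F_0}$ by adding and removing a bounded number of boxes. So there are at most $n^C$ states with a given $\lambda_{F_0}$. By \eqref{eq:branch}, all their dimensions are within a factor $n^C$ of $f^{\lambda_{F_0}}$. By Theorem \ref{thm:char}, \eqref{eq:euler} and $|s_v|\le1$, each weight is at most $n^C(f^{\lambda_{F_0}})^{-\kappa/2}$ in absolute value. By Lemma \ref{lem:zeta}, these states contribute $o(1)$ if the constant $L$ is large enough.

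\emph{The remaining states.} Their number is bounded. Transposing all partitions preserves the absolute value of the weight, so we may assume $\lambda_F=\theta_F[n_F]$ for all $F$. The levels $\ell_F=|\theta_F|$ are bounded and not all zero. By \eqref{eq:dim} and the second part of Theorem \ref{thm:char}, a region together with its cone points contributes $O(n^{\ell_F\eo(F)})$.

At a crossing $v$, put $p_v=\lev\lambda+\lev\nu$ and $q_v=\lev\mu+\lev\mu'$. If $\mu\ne\mu'$, the boxes $\lambda/\mu$ and $\mu'/\nu$ coincide, so $p_v=q_v$. If $\mu=\mu'$, we still have $p_v=q_v$, unless exactly one box of $\lambda/\nu$ lies in the first row. In that last case $|p_v-q_v|=1$ and $s_v=O(1/n)$. Hence $v$ always contributes $O(n^{-\max(p_v,q_v)/2})$, and the state has weight $O(n^\xi)$ with
\[
\xi=\sum_F\ell_F\,\eo(F)-\frac12\sum_v\max(p_v,q_v).
\]

The Gauss--Bonnet formula for a region is
\[
2\pi\eo(F)=-\operatorname{Area}(F)+\int_{\partial F}k_g+\sum_{\text{corners}}(\pi-\text{angle}),
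\]
where $k_g$ is the geodesic curvature. We multiply it by $\ell_F$ and sum over $F$. The curvature of an edge is positive seen from the inner side, and has the opposite value seen from the outer side. The level on the outer side is at least the level on the inner side. So every edge gives a nonpositive contribution.

At a crossing, the quadrants of $\lambda$ and $\nu$ have a common angle $\beta$, and the other two have angle $\pi-\beta$. The crossing therefore gives $(\pi-\beta)p_v+\beta q_v\le\pi\max(p_v,q_v)$. We obtain
\[
\xi\le-\frac1{2\pi}\sum_F\ell_F\operatorname{Area}(F)<0 .
\]
Thus the remaining states also contribute $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fix}}

For a point $i$ fixed by $\phi(\gamma)$, let $H_i$ be the group generated by the $g\in\Gamma_i$ with $gA\cap A\ne\emptyset$. It contains $\gamma$. For $H\in\mathcal{H}_\gamma$ we have $K_H=A$, so the number of $i$ with $H_i=H$ is exactly $\emb_H(\phi)$. The next lemma accounts for the other fixed points.

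\begin{lem}\label{lem:fill}
There is a finite set of finitely generated subgroups $H\le\Gamma$, depending only on $\gamma$ and none virtually cyclic, such that every fixed point $i$ with $H_i\notin\mathcal{H}_\gamma$ is counted by $\emb_H(\phi)$ for some $H$ in this set.
\end{lem}

\begin{proof}
The group $H_i$ contains $\gamma$ and does not preserve $A$, so it is not virtually cyclic. The image of $A$ in $X=\Gamma_i\backslash\HH$ is a connected graph of length at most $l(\gamma)$. Its number of edges is bounded in terms of $\gamma$, because the $g\in\Gamma$ with $gA\cap A\ne\emptyset$ form finitely many double cosets of $\langle\gamma\rangle$. Let $U$ be a thin regular neighborhood of this graph. Both $-\eo(U)$ and the length of $\partial U$ are bounded above in terms of $\gamma$.

Let $U'$ be the union of $U$ with all complementary components that have $\eo\ge0$. Let $H\le\Gamma_i$ be the stabilizer of the lift of $U'$ containing $A$. It contains $H_i$, so $\eo(U)\le\eo(U')<0$. The curves of $\partial U'$ now cut $X$ into pieces of negative orbifold Euler characteristic. They are therefore isotopic to disjoint simple closed geodesics, of no greater length \cite[Chapter 13]{Thu80}. The suborbifold with geodesic boundary that corresponds to $U'$ is $H\backslash K_H$. It is embedded in $X$, so $i$ is counted by $\emb_H$.

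The area and the perimeter of $H\backslash K_H$ are bounded, and hence so is the area of its $1$-neighborhood in $H\backslash\HH$. Unit balls in covers of $O$ have area bounded below, so the diameter of $H\backslash K_H$ is bounded. Since $A\subset K_H$, the group $H$ is generated by elements that move a chosen point of $A$ by a bounded distance. This leaves finitely many possibilities for $H$.
\end{proof}

By Proposition \ref{prop:emb}, each $H\in\mathcal{H}_\gamma$ contributes $w_H(\alpha)+o(1)$ to $\E_\cC[\fix\phi(\gamma)]$, and the groups of Lemma \ref{lem:fill} contribute $o(1)$. This proves the first part of Theorem \ref{thm:fix}. The second part follows from Proposition \ref{prop:tame} and the bound $\fix\le n$. \qed

\section{Strong convergence}\label{sec:strong}

We now prove the main result, with matrix coefficients. For a finite sum $y=\sum_\gamma y_\gamma\otimes\gamma$ with $y_\gamma\in M_N(\mathbb{C})$ and a representation $\pi$, we write $\pi(y)=\sum_\gamma y_\gamma\otimes\pi(\gamma)$.

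\begin{thm}[Main result]\label{thm:strong}
Let $\Gamma$ be a discrete cocompact group of isometries of $\HH$ without reflections. Let $\phi$ be uniform in $\Hom(\Gamma,S_n)$, or in $\Hom_\cC$ for a tame passport $\cC$ of degree $n$. For every $y\in M_N(\mathbb{C})\otimes\mathbb{C}[\Gamma]$, we have $\|\pi_\phi(y)\|\to\|\reg(y)\|$ in probability. Moreover, for every $\delta>0$,
\[
\mathbb{P}\big(\|\pi_\phi(y)\|\ge\|\reg(y)\|+\delta\big)=O(n^{-1/M}).
\]
\end{thm}

\subsection{From characters to polynomials}

We put $u=n^{-1/M}$ and
\[
T(\gamma)=\tfrac12Z\,\E_\cC[\tr\pi_\phi(\gamma)]=\tfrac12Z\,\E_\cC[\fix\phi(\gamma)-1].
\]
We will regard $T(\gamma)$ as a function of $u$ and $\alpha$.

Suppose that $n$ and all $c_{j,d}$ with $d<m_j$ are multiples of $2M$. Then every $c_{j,m_j}$ is even, so the sign condition holds. Thus, for large $n\in2M\mathbb{Z}$, the vectors $\alpha$ of tame passports include a product grid of mesh $O(u)$ in the cube $\{0\le\alpha_{j,d}\le2\}$. Considering the lowest nonzero coefficient gives the following principle.

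\begin{itemize}
\item[$(*)$] If a Laurent polynomial in $u$, with coefficients polynomial in $\alpha$, is $o(u^k)$ on tame passports, then its coefficient of $u^i$ vanishes for every $i\le k$.
\end{itemize}

Following \cite{MPvH25}, we approximate $T$ by truncating a character sum at a level proportional to the word length.

\begin{prop}\label{prop:poly}
There are integers $B_0$ and $B$ with the following property. For $q\ge2$, let $Q(u)=\prod_{i=1}^{B_0q}(1-iu^M)^{B_0}$. For every $\gamma$ of word length at most $q$, there is a polynomial $P_\gamma(u,\alpha)$ of degree at most $Bq$ such that
\[
|Q(u)T(\gamma)/n-P_\gamma(u,\alpha)|\le n^{-q}
\]
for all tame passports of degree $n\ge q^B$.
\end{prop}

\begin{proof}
Constants in this proof do not depend on $q$ or $\gamma$. Let $\E^0$ be the expectation when the generators are independent, with $a_i,b_i$ uniform in $S_n$ and $x_j$ uniform in $\cC_j$. Let $w$ be a word of length at most $q$ representing $\gamma$. The function $\sum_\lambda f^\lambda\chi^\lambda$ is $n!$ times the indicator of the identity, so \eqref{eq:Z} gives
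\begin{equation}\label{eq:free}
2T(\gamma)=\sum_{\lambda\vdash n}f^\lambda\,\E^0\big[(\fix w-1)\chi^\lambda(R)\big].
\end{equation}

\emph{High levels.} Write $\fix w$ as a sum of indicators of closed trajectories. A trajectory visits a set $I$ of at most $q$ points. We subdivide its event by prescribing the values of all $a_i,b_i$ on $I$, and all cycles of the $x_j$ that meet $I$. This gives at most $n^{Cq}$ events in total. The constant $1$ in \eqref{eq:free} is the case $I=\emptyset$. Conditionally on any of these events, the generators remain independent.

Write $\rho=\rho_\lambda$ and $f=f^\lambda$. Outside its prescribed cycles, $x_j$ is uniform in a conjugacy class of a smaller symmetric group. The average of $\rho$ over this class acts on each irreducible summand of the restriction by a normalized character. Theorem \ref{thm:char} and \eqref{eq:branch} give
\[
\|\E\rho(x_j)\|\le n^{Cq}f^{1/m_j-1+\varepsilon}.
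\]

Each $a_i$ or $b_i$ is uniform in a coset of the pointwise stabilizer $G$ of $I$. The restriction of $\rho$ to $G$ has at most $n^q$ irreducible summands $U$, of dimensions $f_U\ge fn^{-q}$. For isomorphic summands, let $J_{UV}$ be the equivariant partial isometry from $V$ onto $U$ given by Young's bases. For $s$ uniform in $G$ and any matrix $X$, Schur orthogonality gives
\begin{align*}
\E[\rho(s)X\rho(s)^{-1}]&=\sum_{U\cong V}f_U^{-1}\tr(J_{VU}X)J_{UV},\\
\E[\tr(X\rho(s))\,\rho(s)^{-1}]&=\sum_{U\cong V}f_U^{-1}J_{VU}XJ_{UV},\\
\E[\rho(s)X\rho(s)]&=\sum_{U\cong V}f_U^{-1}J_{UV}X^tJ_{UV}.
\end{align*}
We apply the first identity to $a_i$, and then the second to $b_i$. This yields $\|\E\rho([a_i,b_i])\|\le n^{6q}f^{-2}$. The third identity yields $\|\E\rho(a_i^2)\|\le n^{3q}f^{-1}$.

A trace is at most $f$ times the operator norm. Taking $\varepsilon$ small, we conclude that the term $\lambda$ of \eqref{eq:free} is at most $n^{Cq}f^{-\kappa/2}$ in absolute value. Let $L$ be a large constant multiple of $q$. By Lemma \ref{lem:zeta}, the levels at least $L$ contribute at most $n^{-q}$, provided that $B$ is large.

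\emph{Low levels.} The permutation $R$ is even, so $\lambda$ and $\lambda^t$ give equal terms. It remains to treat $\lambda=\mu[n]$ with $|\mu|<L$. By \eqref{eq:JT}, $\chi^{\mu[n]}(R)$ is a polynomial, independent of $n$, in the variables $\fix R^k$. Its degree is at most $|\mu|$ when $\fix R^k$ has weight $k$. Likewise, $f^{\mu[n]}$ is a polynomial in $n$ of degree $|\mu|$.

We are left with expectations of products $\prod_i\fix w_i$, for words of total length $O(q)$. As in \cite{Nic94}, we expand such a product over tuples of trajectories. We complete every $x_j$-step to its full cycle, and group the terms by the pattern of coincidences among the points involved. A pattern with $k=O(q)$ points contributes the product of the following factors:
\begin{itemize}
\item the factor $(n)_k$;
\item a factor $1/(n)_{k'}$ for each $a_i$ or $b_i$ with $k'$ prescribed values;
\item a factor of the form \eqref{eq:ratio} for each $x_j$.
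\end{itemize}
Now $n$ and all $c_{j,d}$ are polynomials in $u^{-1}$ and $\alpha$. For large $B_0$, multiplication by $Q(u)/n$ turns the low levels of $T(\gamma)$ into a Laurent polynomial $P_\gamma$ in $u$, polynomial in $\alpha$, with all exponents $O(q)$. Since $T(\gamma)/n$ is bounded, $(*)$ excludes negative powers of $u$.
\end{proof}

For $0\le k\le M$, let $\tau_k(\gamma;\alpha)$ be the coefficient of $u^k$ in $P_\gamma/Q$. Then
\[
T(\gamma)/n=\sum_{k=0}^M\tau_k(\gamma;\alpha)u^k+o(u^M).
\]
By $(*)$, the $\tau_k$ do not depend on $q$ or $w$, and they are invariant under conjugation of $\gamma$.

Fix $o\in\HH$ and put $|g|=d(o,go)$. Let $\mathcal{S}\subset\Gamma$ consist of the elements of finite order, the proper powers and the products of two involutions.

\begin{coro}\label{coro:tau}
For $0\le k\le M$ and $\alpha$ in the cube, $\tau_k(\gamma;\alpha)=0$ if $\gamma\notin\mathcal{S}$, and $|\tau_k(\gamma;\alpha)|\le C(1+|\gamma|)^2$ for all $\gamma$.
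\end{coro}

\begin{proof}
There are finitely many conjugacy classes of elements of finite order. For $\gamma$ of infinite order, Theorem \ref{thm:fix} and $(*)$ show that $\tau_k=0$ for $k<M$. They also show that $\tau_M$ is the sum of $w_H(\alpha)$ over the $H\in\mathcal{H}_\gamma$ other than $\langle\gamma\rangle$. This sum has $O(|\gamma|^2)$ terms, each at most $4$, and it is empty unless $\gamma\in\mathcal{S}$.
\end{proof}

\subsection{Powers and products of involutions}

We next show that $\mathcal{S}$ carries little weight in high powers of $y$. The idea of cutting paths near a geodesic comes from the treatment of proper powers in \cite{MPvH25}. That paper also reports an extension to hyperbolic groups by de la Salle. Here we must also treat products of involutions.

\begin{lem}\label{lem:straight}
There is a constant $C_0$ such that every $\gamma\in\mathcal{S}$ has a factorization $\gamma=g_1\cdots g_k$ with $\sum_i|g_i|\le|\gamma|+C_0$, of one of the forms
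\[
g\cdot t\cdot g^{-1},\qquad g\cdot v\cdot v\cdot v^{b-2}\cdot g^{-1},\qquad g\cdot v\cdot t\cdot v^{-1}\cdot w\cdot t'\cdot w^{-1}\cdot g^{-1},
\]
where $|t|,|t'|\le C_0$ and $2\le b\le C_0|\gamma|$.
\end{lem}

\begin{proof}
Every point of $\HH$ is within bounded distance of the orbit $\Gamma o$. Nonzero rotation angles and translation lengths in $\Gamma$ are bounded away from zero. The case $\gamma=1$ is trivial. If $\gamma$ is a rotation about $z$, then $|\gamma|\ge2d(o,z)-C$. Choosing $go$ near $z$ gives the first form.

Otherwise, let $z$ be the projection of $o$ on the axis of $\gamma$, and let $l=l(\gamma)$. Then $|\gamma|\ge2d(o,z)+l-C$. We again choose $go$ near $z$. If $\gamma=\gamma_0^b$ with $b\ge2$, then $v=g^{-1}\gamma_0g$ satisfies $|v^i|\le il/b+C$ for all $i\ge0$. This gives the second form.

If $\gamma$ is a product of two involutions, the group they generate contains half-turns whose centers are spaced $l/2$ apart along the axis. So $\gamma=\sigma\sigma'$, where $\sigma,\sigma'$ are half-turns about two consecutive centers that have $z$ between them. We choose $gvo$ and $gwo$ near these centers. Then $|v|+|w|\le l/2+C$. The elements $t=(gv)^{-1}\sigma gv$ and $t'=(gw)^{-1}\sigma'gw$ are bounded, and we obtain the third form.
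\end{proof}

\begin{lem}\label{lem:tempered}
For every $y\in M_N(\mathbb{C})\otimes\mathbb{C}[\Gamma]$, there is $C$ such that for all $p\ge2$,
\[
\sum_{\gamma\in\mathcal{S}}\|(y^p)_\gamma\|\le p^C\|\reg(y)\|^p.
\]
\end{lem}

\begin{proof}
We may assume $\|\reg(y)\|=1$. The operator $\mathcal{Y}$ on $\ell^2(\Gamma;\mathbb{C}^N)$ with blocks $\mathcal{Y}(g,g')=y_{g^{-1}g'}$ has norm $1$ and commutes with left translations. The coefficient $(y^p)_\gamma=\mathcal{Y}^p(1,\gamma)$ is a sum over paths from $1$ to $\gamma$ with $p$ steps of bounded length.

Take $\gamma=g_1\cdots g_k$ as in Lemma \ref{lem:straight}, so that $k\le8$. Put $\gamma_i=g_1\cdots g_i$ and $\Omega_i=\{g:|g|\le iC_1\log p\}$. We claim that, for $C_1$ large, every path of at most $p$ steps from $\gamma_{i-1}\Omega_{i-1}$ to $\gamma$ meets $\gamma_i\Omega_i$.

Indeed, the inequality in Lemma \ref{lem:straight} places $\gamma_io$ within bounded distance of the segment $[\gamma_{i-1}o,\gamma o]$. A curve of length $l$ joining the ends of a segment in $\HH$ passes within $O(\log(2+l))$ of each point of that segment \cite[III.H.1.6]{BH99}. We apply this to the path, preceded by the segment from $\gamma_{i-1}o$ to its starting point. That initial segment has length at most $(i-1)C_1\log p$, and the claim follows.

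We cut each path from $1$ to $\gamma$ at its first visit to $\gamma_1\Omega_1$, then at its first visit to $\gamma_2\Omega_2$ from that time on, and so on up to $\gamma_{k-1}\Omega_{k-1}$. For $i\ge1$, let $\Pi_i$ be the projection onto the functions vanishing on $\Omega_i$, and let $\Pi_0$ be the identity. The $i$-th pieces that go from $\gamma_{i-1}a$ to $\gamma_ia'$ in $l$ steps have total weight $(\Pi_i\mathcal{Y})^l(g_i^{-1}a,a')$. For the last piece, the same holds with $\Pi_0$ and $a'=1$. Therefore $\|(y^p)_\gamma\|\le\Phi(g_1)\cdots\Phi(g_k)$, where
\[
\Phi(g)=\sum_{i=0}^7\ \sum_{l=0}^p\ \sum_{a,a'\in\Omega_8}\big\|(\Pi_i\mathcal{Y})^l(g^{-1}a,a')\big\|.
\]
As a function of $g$, each summand comes from a block column of a contraction, so its $\ell^2$ norm is at most $\sqrt N$. There are at most $p^C$ summands. Hence $\|\Phi\|_\infty\le\|\Phi\|_2\le p^C$.

We finally sum over the three forms of Lemma \ref{lem:straight}. There are boundedly many choices of $t,t'$. There are $O(p)$ choices of $b$, since $|\gamma|=O(p)$ on the support of $y^p$. We bound the factors for $t$, $t'$ and $v^{b-2}$ by $\|\Phi\|_\infty$. Each of $g,v,w$ that occurs then occurs in exactly two factors. By the Cauchy--Schwarz inequality, summing over it costs at most $\|\Phi\|_2^2$.
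\end{proof}

\subsection{Proof of Theorem \ref{thm:strong}}

We use two facts on which the polynomial method is based \cite[Section 4]{CGTvH24}.

\begin{enumerate}
\item[(a)] A polynomial $P$ of degree $d$ on an interval of length $l$ satisfies Markov's inequality $\|P'\|_\infty\le2d^2\|P\|_\infty/l$. Hence $\|P\|_\infty$ is at most twice the supremum of $|P|$ on any $l/(4d^2)$-dense subset.
\item[(b)] A compactly supported distribution $\tau$ on $\mathbb{R}$ with $\limsup_p|\tau(t^p)|^{1/p}\le\varrho$ is supported in $[-\varrho,\varrho]$.
\end{enumerate}

By Proposition \ref{prop:tame}, it suffices to treat tame passports, uniformly. After replacing $y$ by a multiple of $y^*y$, we may assume that $y=y^*$ and $\sum_\gamma\|y_\gamma\|\le1$. Put $\varrho=\|\reg(y)\|$. We extend $T$ and $\tau_k$ linearly, taking the trace of the matrix coefficients. Constants may now depend on $y$.

Let $h$ be a real polynomial of degree at most $q$, where $q\ge2$, with $|h|\le1$ on $[-1,1]$. Its Chebyshev expansion shows that the absolute values of its coefficients have sum at most $3^{q+1}$. So $h(y)$ is supported on words of length $O(q)$, and $\sum_\gamma\|h(y)_\gamma\|\le3^{q+1}$. We apply Proposition \ref{prop:poly} with a large multiple of $q$ in place of $q$. This gives a polynomial $P(u,\alpha)$ of degree $O(q)$ with
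\[
|Q(u)T(h(y))/n-P(u,\alpha)|\le Cn^{-2}\qquad\text{for }n\ge n_1=q^{B_1},
\]
where $B_1$ is a large constant. Since $\|h(\pi_\phi(y))\|\le1$, we have $|T(h(y))|\le Cn$. Thus $|P|\le C$ at all these points.

For fixed $n\in2M\mathbb{Z}$ with $n\ge n_1$, we apply (a) to each coordinate of $\alpha$ in turn, using the grid described before $(*)$. This bounds $P(n^{-1/M},\cdot)$ by a constant on the whole cube. The corresponding values of $u$ are $O(n_1^{-1-1/M})$-dense in $[0,n_1^{-1/M}]$. So (a) also bounds $P(\cdot,\alpha)$ by a constant on this interval, for every $\alpha$ in the cube.

By Markov's inequality, the first $M+1$ derivatives of $P$ in $u$ are at most $q^C$ on this interval. We also have $1/Q=1+cu^M+O(q^4u^{2M})$ with $c=O(q^2)$. Taylor's formula now yields a constant $B_2$ such that
\begin{equation}\label{eq:master}
|\tau_k(h(y);\alpha)|\le q^{B_2},\qquad
\Big|T(h(y))-\sum_{k=0}^Mn^{1-k/M}\tau_k(h(y);\alpha)\Big|\le q^{B_2}n^{-1/M}.
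\end{equation}
The second inequality has been shown for $n\ge n_1$. For $n<n_1$, it follows from the first one and $|T(h(y))|\le Cn$, after increasing $B_2$. It therefore holds for all $q\ge2$ and all $n$ above a threshold independent of $q$.

The Chebyshev coefficients of a smooth function decay faster than any power. By \eqref{eq:master}, each map $h\mapsto\tau_k(h(y);\alpha)$ thus extends to a distribution supported in $[-1,1]$. The second inequality extends to smooth $h$, with right side $C_hn^{-1/M}$ independent of $\alpha$.

By Corollary \ref{coro:tau} and Lemma \ref{lem:tempered}, we have $|\tau_k(y^p;\alpha)|\le p^C\varrho^p$ for $p\ge2$. By (b), all these distributions are supported in $[-\varrho,\varrho]$. Choose a smooth $h\ge0$ that vanishes near $[-\varrho,\varrho]$ and equals $1$ for $|t|\ge\varrho+\delta$. Then
\[
\mathbb{P}(\|\pi_\phi(y)\|\ge\varrho+\delta)\le\E_\cC[\tr h(\pi_\phi(y))]=O(n^{-1/M}).
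\]

For the lower bound, every $\gamma\ne1$ has $\E_\cC[\fix\phi(\gamma)]=O(\sqrt n)$. This follows from Theorem \ref{thm:fix} if $\gamma$ has infinite order, and from tameness otherwise. So the normalized trace of $\pi_\phi(y)^{2p}$ converges in probability to $\frac1N\tr(y^{2p})_1$. The canonical trace is faithful in the regular representation, so the $2p$-th root of this limit tends to $\varrho$ as $p\to\infty$. Hence $\|\pi_\phi(y)\|\ge\varrho-\delta$ with probability tending to $1$. \qed

\subsection{Spectral gaps of covers and hypermaps}

An eigenvalue of the Laplacian on $X_\phi$ is \emph{new} if it has an eigenfunction orthogonal to all functions lifted from $O$. The passage from strong convergence to new eigenvalues goes back to \cite{HM23}. We include a short argument that applies to orbifolds.

\begin{coro}\label{coro:gap}
In the setting of Theorem \ref{thm:strong}, for every $\delta>0$, the cover $X_\phi$ has no new eigenvalue below $1/4-\delta$ with probability tending to $1$.
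\end{coro}

\begin{proof}
Let $\mathcal{A}$ be the operator of integration over unit balls of $\HH$. It multiplies a Laplace eigenfunction of eigenvalue $t$ by the Selberg transform $\hat a(t)$. This function is positive and strictly decreasing on $[0,1/4]$, and the norm of $\mathcal{A}$ on $L^2(\HH)$ is $\hat a(1/4)$.

Fix a compact fundamental domain, and let $\mathcal{A}_\gamma$ be the Hilbert--Schmidt operator on it with kernel $1_{d(z,\gamma z')\le1}$. Only finitely many $\mathcal{A}_\gamma$ are nonzero. On the new part of $L^2(X_\phi)$, the operator $\mathcal{A}$ is $\sum_\gamma\mathcal{A}_\gamma\otimes\pi_\phi(\gamma)$. On $L^2(\HH)$, it is $\sum_\gamma\mathcal{A}_\gamma\otimes\reg(\gamma)$. We approximate the $\mathcal{A}_\gamma$ in norm by operators of finite rank and apply Theorem \ref{thm:strong}. The norm on the new part then tends to $\hat a(1/4)$ in probability, which proves the claim.
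\end{proof}

\begin{coro}\label{coro:hypermaps}
Let $1/m_1+1/m_2+1/m_3<1$, and let $n\to\infty$ through the common multiples of the $m_j$ for which $\sum_j(n-n/m_j)$ is even. Choose uniformly a factorization $\sigma_1\sigma_2\sigma_3=1$ in $S_n$ with $\sigma_j$ of cycle type $[m_j^{n/m_j}]$. It is transitive with probability tending to $1$, and the corresponding hyperbolic surface satisfies $\lambda_1\to1/4$ in probability.
\end{coro}

\begin{proof}
This is the passport $\alpha=0$ for a triangle group. The orbifold $O$ is the double of a geodesic triangle, so its eigenvalues are the Dirichlet and Neumann eigenvalues of that triangle. The nonzero ones are at least $1/4$ \cite[Chapter 8]{Bus92}. By Corollary \ref{coro:gap}, with probability tending to $1$, the surface $X_\phi$ is connected and $\lambda_1\ge1/4-\delta$. The opposite bound $\lambda_1\le1/4+o(1)$ holds for all closed hyperbolic surfaces of growing genus \cite{Hub74}.
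\end{proof}

Each rooted hypermap corresponds to $(n-1)!$ transitive factorizations, so the corollary also describes uniform rooted hypermaps with constant degrees. The case $(m_1,m_2,m_3)=(2,3,7)$ with $n=84(g-1)$ is the example in the introduction.

Groups containing reflections are not covered by our results. To treat them in the same way, one would need an analogue of \eqref{eq:frob} and of Theorem \ref{thm:char} for regions with mirror boundary.

\end{document}
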